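# Type II singularities of multiplicity two in curve shortening flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study singular points of closed immersed plane curves moving by curvature at which the tangent flow has multiplicity two. No symmetry or convexity is assumed. We show that the blow-up rate is determined by the number $k$ of self-intersections that disappear into the point. The maximal curvature is asymptotic to $\sqrt{\log|\log(T-t)|/(T-t)}$ if $k=1$, and to a constant multiple of $(T-t)^{-k/(k+1)}$ if $k\ge2$. The rescaled curves converge to the grim reaper. As a consequence, the Angenent–Velázquez law holds at every Type II singularity that absorbs a single crossing, and vanishing $n$-loops have the conjectured "squeezed bow-tie" shape.

**Contents**

1. Introduction and preliminaries
2. Formal matched asymptotics
3. Notation and different scalings
4. Barrier construction in the outer region
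5. Matching at the tip
6. Asymptotic shape of the singularity in the inner region
7. Barriers for the curvature and the amplitude of the outer profile
8. Proof of the main results

## 1. Introduction and preliminaries

Let $X_0:S^1\to\mathbb R^2$ be a smooth closed immersed curve. Its evolution by the *curve shortening flow*
$$X_t=X_{ss},\tag{1.1}$$
where $s$ is arclength, exists on a maximal interval $[0,T)$, and the curvature $\kappa$ becomes unbounded as $t\to T$. We write $\gamma_t$ for the curve at time $t$. Passing to the underlying curve if necessary, we assume that $\gamma_t$ is not a multiple cover.

Embedded curves shrink to round points, by the theorems of Gage–Hamilton [GH] and Grayson [G1]. Immersed curves can form other singularities.

**Definition 1.1.** A point $p$ is *singular* if $\kappa$ is unbounded in every space-time neighborhood of $(p,T)$. The singularity is of *Type I* if $(T-t)\max\kappa^2$ stays bounded, and of *Type II* otherwise.

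Type I singularities are modeled on the self-shrinking curves of Abresch and Langer [AL], see [H]. In the Type II case, Angenent [A3] (for locally convex curves) and Altschuler [Al] showed that rescalings along a suitable sequence of times converge to the *grim reaper* $x=\log\cos y$. Angenent [A2] and Oaks [O] showed that a loop is lost at the singular time. These results do not determine the rate of blow-up.

The exact rate was found by Angenent and Velázquez [AV1] for symmetric, locally convex curves with one node:
$$\kappa_{\max}(t)\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}.\tag{1.2}$$
Here and below, $\sim$ means that the ratio tends to one. Figure-eights were studied by Grayson [G2]. Coiculescu and Schwartz [CS] proved that a class of symmetric figure-eights, stretched to fit a square, converge to a bow-tie.

Singularities that absorb several crossings were exhibited by Angenent and collaborators [A+]. They introduced $n$-loops and conjectured, on formal and numerical grounds, that a vanishing $n$-loop converges to a "squeezed bow-tie". To our knowledge, no exact rate has been proved for general curves, even with a single crossing.

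We determine the rate and the shape at every singular point of the lowest possible multiplicity. Two notions are needed.

At a Type II singular point every tangent flow is a union of $m\ge2$ lines, counted with multiplicity (Lemmas 3.1 and 3.2). We call $m$ the *multiplicity* of the point. It equals the Gaussian density.

For $t$ near $T$, the self-intersections of $\gamma_t$, or *crossings*, are transversal, constant in number, and move continuously. A crossing is *absorbed* by $p$ if it accumulates at $p$ as $t\to T$.

**Theorem 1.2.** *Let $p$ be a singular point of multiplicity two which absorbs $k$ crossings. Let $\kappa_{\max}(t)$ be the maximum of $|\kappa|$ in a sufficiently small fixed neighborhood of $p$. Then $k\ge1$, the tangent flow at $p$ is a unique double line, and:*

*i) if $k=1$, then (1.2) holds;*

*ii) if $k\ge2$, then $\kappa_{\max}(t)\sim C\,(T-t)^{-k/(k+1)}$ for some $C>0$.*

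*Rescaled by $\kappa_{\max}(t)$ around a point of maximal curvature, $\gamma_t$ converges to the grim reaper as $t\to T$, up to a rigid motion.*

To describe the shape, let $H_k(x,t)$ be the polynomial solution of $H_t=H_{xx}$ with $H_k(x,0)=x^k$. For $t<0$ it is a rescaled Hermite polynomial with $k$ simple zeros.

**Theorem 1.3.** *In the setting of Theorem 1.2 there are coordinates centered at $p$ in which, near $(p,T)$, the curve consists of two graphs $y=u_\pm(x,t)$, $a(t)\le x\le b(t)$. They meet at a tip $x=b(t)\downarrow0$. Either $a$ is a negative constant, or the graphs meet at a second tip $a(t)\sim-b(t)$ and the whole curve shrinks to $p$.*

*Put $\Lambda(r)=\pi/(2\log|\log r|)$ if $k=1$, and let $\Lambda$ be a suitable positive constant if $k\geq2$. For every $\varepsilon>0$,*
$$u_+-u_-=\Lambda(\sigma)\big(H_k(x,t-T)+o(\sigma^k)\big)\quad\text{as }\ \sigma:=\max\big(|x|,\sqrt{T-t}\big)\to0,\tag{1.3}$$
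*uniformly for $(1-\varepsilon)a\le x\le(1-\varepsilon)b$. Moreover,*
$$\Lambda(b)\,b^{k+1}\sim(k+1)\pi\,(T-t),\qquad \kappa_{\max}\sim\frac{\pi}{\Lambda(b)\,b^k}.\tag{1.4}$$

The hypothesis on the multiplicity holds automatically in the following two situations.

**Corollary 1.4.** *A singular point of multiplicity $m$ absorbs at least $m-1$ crossings. Hence (1.2) holds at every Type II singular point that absorbs only one crossing. In particular it holds for every figure-eight, that is, every curve with one crossing and rotation number zero.*

By an *$n$-loop* we mean an immersed curve $\{y=\pm u(x),\ a\le x\le b\}$ whose only vertical tangents are at $(a,0)$ and $(b,0)$, and for which $u$ has $n-1$ zeros in $(a,b)$.

**Corollary 1.5.** *Let $n\ge2$. Suppose that $\gamma_t$ is an $n$-loop for all $t<T$ and shrinks to a point. Then Theorems 1.2 and 1.3 apply with $k=n-1$. If the axes are rescaled so that the bounding box of $\gamma_t$ is $[-1,1]^2$, the curves converge in Hausdorff distance to*
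$$\{|x|\le1,\ y=\pm x^{n-1}\}\cup\{x=\pm1,\ |y|\le1\}.$$

This is the limit conjectured in [A+]. Every value of $k$ occurs (Remark 8.1). We do not determine the rates at points of multiplicity three or more.

Our approach has features in common with the work of Choi, Daskalopoulos and King [CDK] on the non-compact Yamabe flow. There, diffusion is negligible in an outer region, and the outer profile dictates the speed of a soliton at the tip. Barriers carry this picture over to solutions without symmetry, and a rigidity statement identifies the inner limit.

We work with a similar picture and, in the same spirit, use barriers in the outer region. In [CDK] the outer profile is prescribed by the initial data, whereas here it must be extracted from an arbitrary solution. We do this by working with the area between the two sheets. It solves an equation for which every convex caloric function is a barrier, all the way up to the tip. A Harnack inequality for solutions with few sign changes (Theorem 8.2) excludes vanishing of infinite order.

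Several other ideas are borrowed. The matching of a Hermite mode to a translating soliton appears in the construction of degenerate neckpinches [AV2]. Claim 4.4 is a three-annulus argument in the style of Simon [S]. The use of the tangent angle in Huisken's formula is due to Neves [N]. Recognizing a translator from a linear relation between angle and height follows Lotay, Schulze and Székelyhidi [LSS].

Section 2 gives the formal picture, and Section 3 reduces the problem to two graphs. Section 4 finds the outer profile up to a slowly varying amplitude. Sections 5 and 6 locate the tip and identify its shape, and Section 7 computes the amplitude. The proofs are completed in Section 8.

## 2. Formal matched asymptotics

This section is only motivation and is not used in the proofs. From now on we translate so that $T=0$ and $p=0$.

Consider two nearly horizontal sheets with gap $v=u_+-u_-$, joined at $x=b(t)\gg\sqrt{|t|}$. In the *parabolic region* $|x|=O(\sqrt{|t|})$ the gap nearly solves the heat equation and has $k$ zeros. We therefore expect $v\approx\Lambda H_k$. In the *outer region* $|x|\gg\sqrt{|t|}$ there is no time left for diffusion, and $v\approx\Lambda x^k$ is frozen.

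In the *inner region* near the tip we expect a grim reaper. A grim reaper of width $h$ has speed and maximal curvature $\pi/h$. Matching its width with the frozen gap gives
$$-b'=\frac{\pi}{\Lambda b^k},\qquad\text{that is,}\qquad\frac{\Lambda b^{k+1}}{k+1}=\pi|t|.\tag{2.1}$$
For $k\ge2$ this is consistent with $b\gg\sqrt{|t|}$.

For $k=1$, set $Z=b/\sqrt{|t|}$ and $\tau=-\log|t|$. Then (2.1) reads $\Lambda Z^2=2\pi$, so $\Lambda$ must decay. The parabolic region feels the tip through a Gaussian factor, which suggests $d\Lambda/d\tau\approx-e^{-Z^2/4}$. This gives $Z^2\approx4\log\tau$, and hence (1.2).

## 3. Notation and different scalings

Constants may depend on the solution. Unless stated otherwise, $o(1)$ refers to $t\to0$.

### 3.1. Standard tools

Let $G(x,t)=(4\pi t)^{-1/2}e^{-x^2/4t}$ and $\rho=\rho_{X_0,t_0}=G(|X-X_0|,t_0-t)$. Huisken's formula [H], in its weighted form, states that
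$$\frac d{dt}\int f\rho\,ds=\int(f_t-f_{ss})\rho\,ds-\int f\,\Big|X_{ss}+\frac{(X-X_0)^\perp}{2(t_0-t)}\Big|^2\rho\,ds.\tag{3.1}$$
It implies that $\gamma_t$ has length at most $Cr$ in any disc of radius $r$. The coordinates $x,y$ and the tangent angle $\theta$ solve $f_t=f_{ss}$.

From $\kappa_t=\kappa_{ss}+\kappa^3$ and $(ds)_t=-\kappa^2ds$, the total absolute curvature is nonincreasing. For a cutoff $\varphi(X)\ge0$ the same equations give
$$\frac d{dt}\int|\kappa|\varphi\,ds\le C_\varphi\int_{\operatorname{supp}\varphi}(\kappa^2+|\kappa|)\,ds.\tag{3.2}$$

We use the Sturmian theorems of [A1, A2]. After the initial time, the following numbers are finite and nonincreasing:

- the number of crossings;
- the number of intersections with a fixed line;
- the number of tangents parallel to a fixed line.

Each drops whenever one of the points counted is degenerate. Points are always counted in the parameter circle.

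We also use the interior estimates for graphs [EH, ES]. If $u_t=u_{xx}/(1+u_x^2)$ and $|u|\le\varepsilon\le1$ on $[-1,1]\times[-1,0]$, then each derivative of $u$ at $(0,0)$ is $O(\varepsilon)$.

### 3.2. Tangent flows

The next lemma is essentially known. We include a proof because we need smooth convergence at all times.

**Lemma 3.1.** *One of the following holds.*

*(a) The singularity is of Type I, and along a sequence $t\to0$ the whole curve $|t|^{-1/2}\gamma_t$ converges in $C^1$ to a closed, locally convex self-shrinker.*

*(b) There is an integer $m$ with the following property. Every sequence $r_i\to0$ has a subsequence along which $r_i^{-1}\gamma_{r_i^2t}$ converges, smoothly on compact subsets of $\mathbb R^2\times(-\infty,0)$, to a static union $\Sigma$ of $m$ lines through the origin. Moreover,*
$$X_i\in\gamma_{t_i},\quad|X_i|+\sqrt{|t_i|}=O(r_i)\quad\Longrightarrow\quad\operatorname{dist}(X_i,\Sigma)=o(r_i).\tag{3.3}$$

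*Proof.* Let $\tau=-\log|t|$ and $d(\tau)=|t|^{-1/2}\max|X|$. By (3.1) there are times $\tau_l\to\infty$, with $\tau_{l+1}-\tau_l\to0$, at which the rescaled dissipation tends to zero. At these times the rescaled curves subconverge in $C^1_{\rm loc}$ to unions of complete self-shrinkers.

By [AL], a complete self-shrinker is a line through the origin or a bounded locally convex curve. In the second case the length bound forces it to be closed and to be the limit of the whole curve. Up to rotation, only finitely many closed self-shrinkers obey our bound on total curvature. Thus the finite limit points of $d(\tau_l)$ form a bounded set.

Since $d(\tau')\le e^{(\tau'-\tau)/2}d(\tau)$ for $\tau'\ge\tau$, either $d$ is bounded or $d\to\infty$. In the first case, short-time estimates starting from the times $\tau_l$ give (a).

Suppose $d\to\infty$ and rescale by $r_i$. Along a subsequence the dissipation tends to zero at almost every time, and at such times all limits are unions of lines through the origin. Hence $X^\perp\to0$, and then $\kappa\to0$, in $L^2_{\rm loc}$ of space-time. By (3.2), the total curvature in any disc tends to zero, locally uniformly in $t<0$.

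The curvature is then locally bounded, since otherwise point selection would produce a non-flat limit with zero total curvature. So the flows converge smoothly to static lines. Their number is the Gaussian density.

Finally, a small disc away from $\Sigma$ misses the rescaled curves at a time close to $0$. Comparison with shrinking circles gives (3.3). ∎

From now on we assume (b).

### 3.3. Coordinate systems

**Lemma 3.2.** *Suppose that the $y$-axis is not contained in some limit $\Sigma$. Then there is a rectangle $Q=\{|x|\le\delta,\ |y|\le\delta'\}$ such that, for $t$ near $0$, the set $\gamma_t\cap Q$ consists of $m$ graphs $u_l$ over intervals $[a_l(t),b_l(t)]$. They satisfy $a_l<0<b_l$, and $u_l(x,t)\to0$ as $(x,t)\to0$.*

*Either $b_l\equiv\delta$, or $b_l$ decreases strictly to $0$. In the second case the endpoint is a vertical tangent shared with another of the graphs, and we call it a tip. The analogous statement holds for $a_l$. There is at least one tip, so $m\ge2$.*

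*Proof.* For $t$ near $0$ the vertical tangents are nondegenerate and constant in number. They cut $\gamma_t$ into graphs. Local maxima of $x$ strictly decrease and local minima strictly increase, so the domains of these graphs shrink with time.

Choose $\varepsilon$ so that $\Sigma$ misses $\{|x|\le\varepsilon,\ y=\pm1\}$, and let $Q_i=\{|x|\le\varepsilon r_i,\ |y|\le r_i\}$. By (3.3), for large $i$ the curve avoids the horizontal sides of $Q_i$ for all $t\ge-r_i^2$. By connectedness, the part of each graph over $|x|\le\varepsilon r_i$ stays inside $Q_i$ or stays outside.

At $t=-r_i^2$ exactly $m$ graphs are inside, and they span the width of $Q_i$. Since the $Q_i$ are nested, they are the same graphs for all large $i$. We take $Q=Q_i$, with $\varepsilon r_i$ smaller than the modulus of every nonzero limit of an endpoint.

If there were no tip, interior estimates would show that the origin is not singular. ∎

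**Proposition 3.3.** *If $m=2$, or if $\gamma_t$ shrinks to the origin, then each $\Sigma$ is a single line of multiplicity $m$. If $m=2$, this line does not depend on the sequence.*

*Proof.* Suppose $\Sigma$ contains two distinct lines. Choose lines $\ell,\ell'\not\subset\Sigma$ through the origin such that each pair of opposite sectors between them contains a line of $\Sigma$. At time $-r_i^2$, remove from the curve its $m$ sheets in $B_{r_i}$.

By Lemma 3.2, in a fixed neighborhood of the origin the curve meets each of $\ell,\ell'$ only $m$ times. These points lie on the removed sheets. So any remaining arc contained in that neighborhood stays in one sector.

If $\gamma_t$ shrinks to the origin, this applies to all remaining arcs. If $m=2$, it applies to the arc through a tip, which joins the two sheets. Either way all sheets lie in the same pair of opposite sectors, a contradiction.

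Now let $m=2$, and suppose that two different lines arise, along $r_i$ and $r_i'$.

Assume first that $\gamma_t$ does not shrink to the origin. Choose $\ell,\ell'$ separating the two lines as above. The curve contains an arc from $B_{\sqrt{|t|}}$ to a circle of fixed radius. By (3.3), this arc lies in different sectors at the radii $r_i$ and $r_i'$, whenever these are small and exceed $\sqrt{|t|}$. Its number of intersections with $\ell\cup\ell'$ is then unbounded as $t\to0$, which is impossible.

Assume next that $\gamma_t$ shrinks to the origin. Lemma 3.2 applies with any line through the origin as the $y$-axis, so each such line eventually meets $\gamma_t$ exactly twice, transversally. By compactness of the set of lines and the Sturmian theorem, from some time on this holds for all of them simultaneously. Then $\gamma_t$ is star-shaped and embedded. It shrinks to a round point [GH, G1], contradicting (b). ∎

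### 3.4. Functions and scalings

Until the end of Section 7 we assume $m=2$ and take the tangent line as the $x$-axis. After a reflection, the two graphs $u_\pm$ share a tip $b(t)\downarrow0$, and we label them so that $u_+>u_-$ near it. Either $a\equiv-\delta$, or $a(t)\uparrow0$ is a second tip. We set
$$\sigma=\max(|x|,\sqrt{|t|}),\qquad\tau=-\log|t|,\qquad z=\frac x{\sqrt{|t|}},\qquad Z=\frac{b}{\sqrt{|t|}}.$$
By Lemma 3.1, $Z\to\infty$, and likewise $|a|/\sqrt{|t|}\to\infty$.

By (3.3), $u_\pm=o(\sigma)$ as $\sigma\to0$. The domains grow backward in time, so interior estimates give, for each $\varepsilon>0$ and $l\ge0$,
$$\partial_x^lu_\pm=o(\sigma^{1-l})\quad\text{as }\sigma\to0,\qquad(1-\varepsilon)a\le x\le(1-\varepsilon)b.\tag{3.4}$$

Let $\vartheta_\pm=\arctan\partial_xu_\pm$, so that $\partial_tu_\pm=\partial_x\vartheta_\pm$. A tangent angle that is continuous through the right tip is given by $\theta=\vartheta_-$ on $u_-$ and $\theta=\pi+\vartheta_+$ on $u_+$.

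Our main unknowns are the gap and the *area function*
$$v=u_+-u_-,\qquad U(x,t)=\pi|t|-\int_x^{b(t)}v(x',t)\,dx'.$$
At the tip, $v=0$ and $\vartheta_+-\vartheta_-=-\pi$. Hence
$$U_x=v,\qquad U_t=\vartheta_+-\vartheta_-=A\,U_{xx},\qquad0<A\le1,\qquad U(b(t),t)=\pi|t|,\tag{3.5}$$
where $A$ is the mean of $(1+\xi^2)^{-1}$ over $\xi$ between $\partial_xu_-$ and $\partial_xu_+$. In the region (3.4), $A\to1$ smoothly at scale $\sigma$. Since $A\le1$, *every convex solution of the heat equation is a supersolution of (3.5).*

We have $|U_t|\le\pi$. Integrating at fixed $x$ until the tip arrives gives
$$|U(x,t)|\le\pi|t|\qquad\text{for }0\le x\le b(t).\tag{3.6}$$

If $a$ is a tip, then $\frac d{dt}U(a(t),t)=\pm\pi$ and $U(a(t),t)\to0$. It follows that the area function built from the left tip is $U$ or $-U$. Every statement about the right tip therefore has a counterpart for the left one.

## 4. Barrier construction in the outer region

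We first show that the profile ahead of the tip is frozen.

**Lemma 4.1.** *For each $L>1$ we have $U(b(t),t')=(\pi+o(1))|t|$, uniformly for $t'\in[Lt,t]$.*

*Proof.* Let $f\ge0$ be smooth and convex, vanishing exactly on $[-\varepsilon,\pi+\varepsilon]$. Consider the arc $\{x\ge0\}$ through the tip. At late times $f(\theta)$ vanishes near the ends of this arc, so its extension by zero is a subsolution of the heat equation on $\gamma_t$.

The arc collapses to the origin. Thus (3.1) gives, for each late $t_0$,
$$\limsup_{t\to0}\ \max f(\theta)\le\int_{\gamma_{t_0}}f(\theta)\,\rho_{0,0}\,ds.$$
The right side tends to zero as $t_0\to0$, by Lemma 3.1. Hence $-o(1)\le\theta\le\pi+o(1)$ on the arc, and so
$$v_x\le o(1)\qquad\text{on }[0,b).\tag{4.1}$$

Next we show that $\sup_{[0,b]}|v|=o(\sqrt{|t|})$. Suppose $v(x_0,t)\ge\varepsilon\sqrt{|t|}$ along a sequence. Then $x_0/\sqrt{|t|}\to\infty$. By (4.1), $v\ge\varepsilon\sqrt{|t|}/2$ on an interval to the left of $x_0$ that is much longer than $\sqrt{|t|}$. This contradicts (3.6). If $v(x_0,t)\le-\varepsilon\sqrt{|t|}$, we argue to the right of $x_0$ instead, using $v(b,t)=0$.

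Let $J=[b(t)-\sqrt{|t|},\,b(t)]$. At all times in $[Lt,t]$,
$$\int_J|U_t|\,dx\le\int_J|v_x|\,dx\le2\int_J(v_x)_+\,dx+2\sup_J|v|=o(\sqrt{|t|}).$$
So the mean of $U$ over $J$ changes by $o(|t|)$ during this time interval. The oscillation of $U$ on $J$ is also $o(|t|)$, and $U(b(t),t)=\pi|t|$. ∎

We can now identify $U$ in the parabolic region.

**Proposition 4.2.** *There is an integer $j\ge2$ such that $c(r):=\partial_x^jU(0,-r^2)/j!$ is nonzero for small $r$, and*
$$\frac{U(rx,r^2t)}{c(r)\,r^j}\to H_j(x,t)\qquad\text{as }r\to0,$$
*smoothly on compact subsets of $\mathbb R\times(-\infty,0)$.*

*Proof.* The zeros of $U_x=v$ in $(a,b)$ are crossings. So $U(\cdot,t)$ has a bounded number of sign changes and vanishes on no interval. Theorem 8.2, whose proof is independent of the rest of the paper, gives for small $r$
$$\sup_{|x|\le2r}|U(x,-4r^2)|\le C\sup_{|x|\le r}|U(x,-r^2)|.$$
Hence there is $\mu_0\ge2$ such that $\sup_{|x|\le r}|U(x,-r^2)|\ge r^{\mu_0}$ along a sequence $r\to0$.

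Fix an even integer $M>\mu_0+1$ and define
$$N(r)=r^M+\sup_x\frac{|U(x,-r^2)|}{(1+x^2/r^2)^{M/2}},\qquad U^r(x,t)=\frac{U(rx,r^2t)}{N(r)}.$$
By (3.6) and $|v|\le C\sigma$, we have $N(r)\le Cr^2$.

**Claim 4.3.** *There is a constant $C$ such that, for every $L>1$ and all $r\le r(L)$,*
$$|U^r(x,t)|\le C(1+x^2)^{M/2}\qquad\text{for }-1\le t\le-1/L.$$

*Proof of Claim 4.3.* For $-1\le t\le0$, the function $H_M(x,t+2)$ is convex, caloric, and comparable to $(1+x^2)^{M/2}$. A fixed multiple of it dominates $|U^r|$ at $t=-1$.

It also dominates at a tip. Indeed, by Lemma 4.1, $|U^r|$ at a tip is at most twice its value at the same $x$ and $t=-1$. If $a\equiv-\delta$, it dominates at the left end because $N(r)\ge r^M$. The claim follows from the maximum principle. ∎

**Claim 4.4.** *For each non-integer $\mu\in(0,M)$ there is $q\in(0,\frac12)$ such that, for small $r$,*
$$N(qr)\ge q^\mu N(r)\quad\Longrightarrow\quad N(q^2r)\ge q^\mu N(qr).$$

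*Proof of Claim 4.4.* Along any sequence $r\to0$, the functions $U^r$ subconverge on $\mathbb R\times(-1,0)$ to a caloric function $\hat U$ with $|\hat U|\le C(1+x^2)^{M/2}$. For $|x|\le1$ and $-\frac14\le t<0$, Taylor's theorem gives
$$\hat U=\sum_{l<M}c_lH_l+O\big((x^2+|t|)^{M/2}\big),\qquad|c_l|\le C.$$

Let $F(\lambda)=\max_l|c_l|\lambda^l$ for $\lambda\le\frac12$. By Claim 4.3, the region $|x|\ge1$ contributes at most $C\lambda^M$ to $N(\lambda r)/N(r)$. All norms on polynomials of degree less than $M$ are equivalent. So every limit point of $N(\lambda r)/N(r)$ along the subsequence lies in
$$\big[\,C^{-1}F(\lambda)-C\lambda^M,\ \ CF(\lambda)+C\lambda^M\,\big],\tag{4.2}$$
where $C$ depends neither on $\lambda$ nor on the sequence.

Suppose $N(qr)\ge q^\mu N(r)$ along the sequence, with $q$ small. Then $F(q)\ge C^{-1}q^\mu$, so the maximum defining $F(q)$ is attained at some $l<\mu$. Hence $F(q^2)\ge q^{\lfloor\mu\rfloor}F(q)$. By (4.2),
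$$\liminf\frac{N(q^2r)}{N(qr)}\ge C^{-1}q^{\lfloor\mu\rfloor}>q^\mu.\qquad∎$$

Apply Claim 4.4 along a geometric sequence of radii. Claim 4.3 gives $N(r')\le CN(r)$ for $qr\le r'\le r$, which controls the intermediate radii. So for each non-integer $\mu\in(0,M)$, one of the inequalities
$$N(r')\ge C_\mu^{-1}(r'/r)^\mu N(r),\qquad N(r')\le C_\mu(r'/r)^\mu N(r)$$
holds for all small $r'\le r$. The first fails for $\mu<2$, and the second fails for $\mu>\mu_0$.

Let $j\in[2,\mu_0]$ be the infimum of the $\mu$ for which the first holds. For every $\varepsilon>0$ and all small $r'\le r$,
$$C_\varepsilon^{-1}(r'/r)^{j+\varepsilon}\le N(r')/N(r)\le C_\varepsilon(r'/r)^{j-\varepsilon}.\tag{4.3}$$
Therefore $U^r$ subconverges on all of $\mathbb R\times(-\infty,0)$, and each limit satisfies
$$|\hat U|\le C_\varepsilon\max\big(|t|^{(j+\varepsilon)/2},|t|^{(j-\varepsilon)/2}\big)\,(1+x^2/|t|)^{M/2}.$$
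Since $j<M$, (4.2) and (4.3) show that $\hat U\not\equiv0$.

The Hermite coefficients $\int\hat U\,\partial_x^lG(x,|t|)\,dx$ do not depend on $t$. Letting $t\to0$ and $t\to-\infty$, we see that they vanish unless $l=j$. So $j$ is an integer, and every limit is a nonzero multiple of $H_j$. This proves the proposition. ∎

The proof also shows that $N(r)$ is comparable to $|c(r)|r^j$. Moreover, $c$ is *slowly varying*: $c(\lambda r)/c(r)\to1$ as $r\to0$, locally uniformly in $\lambda>0$. By iteration, for every $\varepsilon>0$ and all small $r'\le r$,
$$C_\varepsilon^{-1}(r'/r)^\varepsilon\le c(r')/c(r)\le C_\varepsilon(r/r')^\varepsilon.\tag{4.4}$$

A second barrier extends the expansion to the outer region.

**Proposition 4.5.** *In the region (3.4), for $l=0,1,2$,*
$$\partial_x^lU=c(\sigma)\big(\partial_x^lH_j(x,t)+o(\sigma^{j-l})\big)\qquad\text{as }\sigma\to0.\tag{4.5}$$

*Proof.* Take a sequence $(x_i,t_i)\to0$ in this region. If $x_i/\sqrt{|t_i|}$ is bounded, Proposition 4.2 applies. So we may assume $x_i\gg\sqrt{|t_i|}$, the case of negative $x_i$ being the same.

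With $r=x_i$, the function $U^r$ is defined on $[0,1+\varepsilon]\times[-1,t_i/r^2]$. By (4.3),
$$|U^r|\le C(1+x^2/|t|)^{M/2}$$
there. Consider
$$B(x,t)=\int_0^\infty\lambda^{M-1}e^{\lambda x+\lambda^2t}\,d\lambda,\qquad t<0.$$
This function is convex and caloric. It satisfies $B(0,t)=C_M|t|^{-M/2}$, and $B\le C|x|^{-M}$ for $x<0$. The maximum principle gives
$$|U^r|\le C+C\,B(x-1-\varepsilon,t).$$

Thus $U^r$ is uniformly bounded near $x=1$ up to the final time $t_i/r^2$. By (3.4) and interior estimates, so are its derivatives. The convergence in Proposition 4.2 therefore extends to the points $(1,t_i/r^2)$, which is (4.5). ∎

## 5. Matching at the tip

We now prove the matching relation (2.1). Write $g(r)=c(r)r^j$.

**Proposition 5.1.** *We have $c>0$ and $g(b(t))\sim\pi|t|$. Consequently $b(Lt)/b(t)\to L^{1/j}$ for each $L>0$, and $b=|t|^{1/j+o(1)}$. If $a$ is a tip, then $a\sim-b$.*

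*Proof.* Apply (3.6) and (4.5) at $x=(1-\varepsilon)b$, and let $\varepsilon\to0$. This gives
$$|g(b(t))|\le(\pi+o(1))|t|.\tag{5.1}$$
In particular $b\le C|t|^{1/(j+1)}$.

Call $t$ *good* if $b(t)\le(1-\eta)b(4t)$. If $\eta>0$ is small, the power decay of $b$ shows that there are good times arbitrarily close to $0$. We also require $(1-\eta)^j>\frac12$.

At a good time the point $(b(t),4t)$ lies in the outer region. By Lemma 4.1 and (4.5),
$$\pi|t|\sim U(b(t),4t)\sim g(b(t))\qquad\text{along good times}.\tag{5.2}$$
Hence $c>0$.

Let $t$ be a late good time and let $t'\in[t/2,t/4]$. By (5.1) and (5.2),
$$g(b(t'))\le\big(\tfrac12+o(1)\big)\,g(b(t)).$$
Since $c$ is slowly varying, it follows that $b(t')\le(1-\eta)b(t)\le(1-\eta)b(4t')$. So $t'$ is good.

By induction, all late times are good. The remaining statements follow from (5.2) and (4.4), and from the same argument at the left tip. ∎

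## 6. Asymptotic shape of the singularity in the inner region

The gap that the outer profile presents to the tip is
$$h(t):=j\,c(b)\,b^{j-1}\sim\frac{j\pi|t|}{b}.$$
Note that $h=o(\sqrt{|t|})$.

**Proposition 6.1.** *Rescaled by $1/h(t)$ around the tip, $\gamma_t$ converges smoothly on compact sets to a grim reaper of width one. Moreover,*
$$\max_{x\ge0}|\kappa|\sim\frac\pi h,\qquad0<v\le(1+o(1))h\quad\text{on }[b/2,b),\tag{6.1}$$
*and the maximum is attained at distance $o(h)$ from the tip.*

*Proof.* Take $t_i\to0$ and $x_i\in[b/2,b]$. Throughout the proof, $b=b(t_i)$, $r=\sqrt{|t_i|}$ and $Z=b/r$.

By Proposition 5.1 there is $\varepsilon>0$ such that, at time $2t_i$, the interval $J=\{|x-x_i|\le\varepsilon b\}$ lies in the outer region. Put $h_i=v(x_i,2t_i)$. By (4.5),
$$h_i\sim(x_i/b)^{j-1}h(t_i),$$
so $h_i$ is comparable to $r^2/b$.

Let $y=\ell(x)$ be the tangent line of $u_-(\cdot,2t_i)$ at $x_i$. Its slope is $o(1)$. On the arc $\{x\ge0\}$, the function
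$$F=y-\ell(x)-\frac{h_i}{\pi}\,\theta$$
solves $F_t=F_{ss}$.

**Claim 6.2.** *We have $F=o(h_i)$ uniformly on $\{|x-x_i|\le r,\ 2t_i\le t\le t_i\}$.*

*Proof of Claim 6.2.* On $J$ at time $2t_i$, (3.4) and (4.5) give
$$\vartheta_\pm=o(1),\qquad\partial_x^2u_-=o(1/b),\qquad|v_x|\le Ch_i/b.$$
Hence, on both sheets over $J$,
$$|F|\le o(h_i)\Big(1+\frac{(x-x_i)^2}{r^2}\Big).$$
On the rest of the arc, at the same time, $|F|\le C|x-x_i|$.

Let $\chi(x)$ be a standard cutoff, equal to $0$ for $x\le b/8$ and to $1$ for $x\ge b/4$. Outside the strip $b/8\le x\le b/4$ we have $(\partial_t-\partial_s^2)(\chi F^2)\le0$. Inside the strip, $|F|\le Cb$ and $|F_s|\le C$, so this expression is at most $C$.

Apply (3.1) to $\chi F^2$, starting at time $2t_i$, with the kernel centered at any point of the curve in the stated region. The strip and the complement of $J$ are at distance at least $b/C$ from the center. Using the length bound, we obtain
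$$F^2\le o(h_i^2)+Cb^2e^{-Z^2/C}.$$
Since $b\le CZ^2h_i$, the right side is $o(h_i^2)$. ∎

The claim says that
$$\theta=\pi\,\frac{y-\ell(x)}{h_i}+o(1).\tag{6.2}$$
It follows that $|\kappa|\le C/h_i$ on $\{|x-x_i|\le r/2,\ \frac32t_i\le t\le t_i\}$. Otherwise point selection at a scale $o(h_i)$ would give a smooth non-flat limit, on which $\theta$ is constant by (6.2).

Now rescale by $1/h_i$ around a point of $\gamma_{t_i}$ with abscissa $x_i$. The arcs through this point subconverge smoothly to a complete curve on which $\theta-\pi y$ is constant. Thus $\kappa=\pi\sin\theta$ on the limit, which is therefore a horizontal line or a grim reaper of width one.

If $x_i=b$, the limit has a vertical tangent and is the grim reaper. Conversely, if the limit is a grim reaper, its vertical tangent is the limit of the tip. Then $b-x_i=O(h_i)$ and $h_i\sim h(t_i)$. Finally, (3.4) gives $|\kappa|=o(1/r)$ for $0\le x\le b/2$. These facts prove the statements about convergence and curvature.

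Evaluating (6.2) on both sheets gives
$$v(x_i,t_i)=\frac{h_i}\pi\,(\pi+\vartheta_+-\vartheta_-)+o(h_i).$$
By (4.1), $\vartheta_+-\vartheta_-\le o(1)$, and the upper bound for $v$ follows.

Suppose $v(x_i,t_i)\le0$ with $x_i<b$. Then $\vartheta_-\to\pi/2$, so the limit is a grim reaper and the base point is at distance $o(h_i)$ from the tip. There the curve is a graph over the $y$-axis, which forces $v>0$. This contradiction completes the proof. ∎

## 7. Barriers for the curvature and the amplitude of the outer profile

It remains to find $c(r)$. We first measure the influence of the tips on the parabolic region.

For either sheet, write $\vartheta=\vartheta_\pm$ and $\psi=\vartheta_z$, as functions of $(z,\tau)$. From $\vartheta_t=\cos^2\vartheta\,\vartheta_{xx}$ we get
$$\psi_\tau=\cos^2\vartheta\,\psi_{zz}-\Big(\frac z2+\psi\sin2\vartheta\Big)\psi_z-\frac\psi2.\tag{7.1}$$

**Lemma 7.1.** *Let $0<\nu<\frac14$ and $0<\varepsilon<1$. Suppose that, for large $\tau$, the function $\eta(\tau)$ satisfies*
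$$\eta'\ge-\big(\tfrac14-\nu\big)\eta,\qquad\eta\ge e^{-\nu(1-\varepsilon)^2Z^2}.$$
*Then, for large $\tau$,*
$$|\psi|\le C\eta\,e^{\nu z^2}\quad\text{for }|z|\le(1-\varepsilon)Z,\qquad|\vartheta_\tau(0,\tau)|\le C\eta.$$

*Proof.* In this region $\psi=o(1)$, by (3.4) and Proposition 5.1. Regard (7.1) as a linear equation with $\psi\sin2\vartheta$ as a given coefficient. Its right side, applied to $e^{\nu z^2}$, is at most
$$\Big(2\nu-\tfrac12-\nu(1-4\nu)z^2+o(1)|z|\Big)e^{\nu z^2}\le-\big(\tfrac14-\nu\big)e^{\nu z^2}.$$
So $\eta e^{\nu z^2}$ is a supersolution, and it is at least $1$ on the lateral boundary. This gives the first bound. The second follows from $\vartheta_\tau=\cos^2\vartheta\,\psi_z$ at $z=0$ and interior estimates. ∎

**Proposition 7.2.** *If $j\ge3$, then $c(r)$ has a finite positive limit as $r\to0$.*

*Proof.* By Proposition 5.1, $Z\ge e^{\tau/7}$ for large $\tau$. Lemma 7.1 applies with $\nu=\frac18$, $\varepsilon=\frac12$ and $\eta=e^{-\tau/8}$. Since $\vartheta_\pm(0,\tau)\to0$, integration yields
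$$0\le1-A\le C(|\vartheta_+|+|\vartheta_-|)\le Ce^{-\tau/8}e^{z^2/8}\qquad\text{for }|z|\le2\tau.$$
On the same set, interior estimates give
$$|U|+|t|\,|U_{xx}|\le C\,c(\sqrt{|t|})\,|t|^{j/2}(1+|z|)^M.$$

Let $\chi=\chi(z/\tau)$ be a cutoff, equal to $1$ for $|z|\le\tau$ and to $0$ for $|z|\ge2\tau$. Put
$$\Gamma=\frac1{j!}(-\partial_x)^jG(x,|t|),\qquad I=\int U\chi\Gamma\,dx.$$
By Proposition 4.2 and dominated convergence, $I\sim c(\sqrt{|t|})$. Since $\Gamma_t=-\Gamma_{xx}$,
$$\frac{dI}{dt}=\int(A-1)U_{xx}\chi\Gamma\,dx+\int U\,(\chi_t\Gamma+2\chi_x\Gamma_x+\chi_{xx}\Gamma)\,dx.$$
The kernel $\Gamma$ contains the factor $e^{-z^2/4}$. The bounds above therefore give $|dI/d\tau|\le Ce^{-\tau/8}I$, and so $\log I$ converges. ∎

**Proposition 7.3.** *If $j=2$, then $Z^2\sim4\log\tau$ and $c(r)\sim\pi/(4\log|\log r|)$.*

*Proof.* Let
$$\alpha(\tau)=(\vartheta_+-\vartheta_-)(0,t)=U_t(0,t),\qquad\beta=\frac\pi{2\alpha}.$$
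Since $H_2=x^2+2t$, Proposition 4.2 gives $\alpha\sim2c(\sqrt{|t|})$ and $\alpha'/\alpha\to0$. Proposition 5.1 gives
$$Z(\tau)^2\,\alpha(\tau-2\log Z)\to2\pi.$$
By (4.4), $\alpha(\tau)=Z^{-2+o(1)}$.

Lemma 7.1 now applies with $\eta=\alpha^{10}$, so $\alpha^{-9}$ has bounded derivative. Thus $\alpha(\tau-2\log Z)\sim\alpha(\tau)$, and we obtain
$$Z^2\sim4\beta,\qquad\beta'\to0.\tag{7.2}$$
It suffices to prove $\beta\sim\log\tau$.

*Upper bound.* Fix $\lambda\in(0,1)$. By (7.2), Lemma 7.1 applies with $\eta=e^{-\lambda\beta}$, provided $4\nu(1-\varepsilon)^2>\lambda$. Hence $|\beta'|\le C\beta^2e^{-\lambda\beta}$. Integrating and letting $\lambda\to1$ gives $\beta\le(1+o(1))\log\tau$.

*Lower bound.* Choose a smooth convex $f\ge0$ with $f''(\pi/2)>0$ and $f(\theta)=|\theta-\pi/2|$ for $|\theta-\pi/2|\ge\pi/4$. Set
$$\Theta=\int f(\theta)\,\rho_{0,0}\,ds.$$

If $a$ is a tip, then $v<0$ near it, by (4.5) and the left-hand version of (6.1). So $\theta\to\pi/2$ there along both graphs, and $\theta$ is a smooth function on the whole closed curve. If $a\equiv-\delta$, we integrate over the two graphs with a fixed cutoff near $x=-\delta$. This adds an error $O(e^{-1/(C|t|)})$ to (3.1).

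**Claim 7.4.** $\Theta=\pi+\alpha+o(\alpha)$.

*Proof of Claim 7.4.* Use Lemma 7.1 with $\eta=\alpha^{10}$, $\nu=\frac18$ and $\varepsilon=\frac12$. Since $\partial_tu_\pm=\psi/\sqrt{|t|}$ and $\eta'/\eta\to0$, we have $u_\pm(0,t)=O(\eta\sqrt{|t|})$.

So on $|z|\le Z/2$, each rescaled sheet is within $C\eta e^{z^2/8}$, in $C^1$, of the line through the origin with angle $\vartheta_\pm(0,t)$. Such a line has Gaussian length one. Therefore
$$\Theta=f(\vartheta_-(0,t))+f(\pi+\vartheta_+(0,t))+O\big(\eta+e^{-Z^2/C}\big).$$
The first two terms add up to $\pi+\alpha$. ∎

By Proposition 6.1, we have $f''(\theta)\kappa^2\ge1/(Ch^2)$ on an arc of length $h/C$ around the tip. On this arc $|X|\sim b$. Since $f(\theta)_t-f(\theta)_{ss}=-f''(\theta)\kappa^2$, formula (3.1) gives
$$\frac{d\Theta}{d\tau}\le-e^{-(1+o(1))Z^2/4}+O\big(e^{-1/(C|t|)}\big).$$
The error term is negligible, by the upper bound on $\beta$.

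Put $\tilde\beta=\pi/(2(\Theta-\pi))$. By Claim 7.4, $\tilde\beta\sim\beta$. For each $\lambda>1$ we obtain $\tilde\beta'\ge e^{-\lambda\tilde\beta}$ for large $\tau$. Integrating and letting $\lambda\to1$ gives $\beta\ge(1-o(1))\log\tau$. ∎

## 8. Proof of the main results

*Proof of Theorems 1.2 and 1.3.* The tangent flow is a unique double line by Proposition 3.3. The description by two graphs follows from Lemma 3.2 and Proposition 5.1.

Since $\partial_xH_j=jH_{j-1}$, Proposition 4.2 shows that $v$ has exactly $j-1$ zeros in $|z|\le R$, for $R$ large and $t$ near $0$. By (4.5) and (6.1), it has no other zeros in $(a,b)$ near the origin. Hence $k=j-1\ge1$.

Propositions 7.2 and 7.3 give $jc(r)\sim\Lambda(r)$. Thus (4.5) gives (1.3). Propositions 5.1 and 6.1, applied at each tip, give (1.4) and the convergence to the grim reaper. When $a$ is constant, (3.4) shows that the part $x\le0$ does not affect $\kappa_{\max}$.

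By (1.4), $\kappa_{\max}\sim b/((k+1)|t|)$. For $k=1$ we have $b\sim2\sqrt{|t|\log\tau}$, which gives (1.2). For $k\ge2$ we get
$$\kappa_{\max}\sim\Big(\frac\pi\Lambda\Big)^{\frac1{k+1}}\big((k+1)|t|\big)^{-\frac k{k+1}}.\qquad∎$$

*Proof of Corollary 1.4.* If $m$ sheets are divided into at least two classes, then at least $m-1$ pairs of sheets lie in different classes. So the first assertion holds if some $\Sigma$ contains distinct lines. Assume that every $\Sigma$ is a single line.

For small $r$, the curve $r^{-1}\gamma_{-r^2}$ has $m$ sheets in $B_3$. Let $D(r)$ be the largest distance from a point of one sheet, lying in $B_2$, to another sheet. Then $D(r)>0$ and $D(r)\to0$. Choose $r_i\to0$ with $D(r)\le2D(r_i)$ for all $r\le r_i$.

Rescale by $r_i$ and write the sheets as graphs $u_1,\dots,u_m$ over a limit line. The functions $(u_l-u_{l'})/D(r_i)$ solve equations $w_t=(Aw_x)_x$ with $A\to1$ smoothly, and they have a bounded number of zeros. For each fixed $t\in[-1,0)$ and large $i$, they are bounded by $3\sqrt{|t|}$ on $|x|\le\sqrt{|t|}$.

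By Theorem 8.2 they subconverge to caloric functions $W_{ll'}$ on $\mathbb R\times(-\infty,0)$. These satisfy $W_{ll'}(0,t)\to0$ as $t\to0$. By the normalization, not all of them vanish at $t=-1$.

Applying Theorem 8.2 along a chain of $O(1+x^2)$ cylinders of size comparable to $1/(1+|x|)$ gives $|W_{ll'}|\le Ce^{Cx^2}$ on compact time intervals. So the maximum principle holds for $W_{ll'}$. If $W_{ll'}(\cdot,-1)$ were nonzero and of one sign, then $|W_{ll'}(0,t)|$ would stay bounded below as $t\to0$. Hence every nonzero $W_{ll'}(\cdot,-1)$ changes sign.

The relation $W_{ll'}(\cdot,-1)\equiv0$ divides the sheets into at least two classes, and sheets in different classes cross. At time $-r_i^2$ there are thus at least $m-1$ crossings within $O(r_i)$ of the origin. This proves the first assertion.

If only one crossing is absorbed, then $m=2$ and $k=1$. For a figure-eight, alternative (a) of Lemma 3.1 is impossible, because a locally convex curve has nonzero rotation number. ∎

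*Proof of Corollary 1.5.* In alternative (a) of Lemma 3.1, the limit would have only two vertical tangents. It would then be embedded, and so would $\gamma_t$. Hence (b) holds.

By Proposition 3.3 and the symmetry, each $\Sigma$ is the $x$-axis or the $y$-axis. If the $x$-axis occurs, then $m=2$, because vertical lines meet $\gamma_t$ at most twice.

Suppose only the $y$-axis occurs. Apply Lemma 3.2 with the axes interchanged, and consider the two graphs over the $y$-axis through $(a,0)$ and $(b,0)$. Neither meets the $x$-axis again, so they are separated by the vertical line through any crossing. Their difference $w$ is thus positive, and $w(0,t)=o(\sqrt{|t|})$.

Rescale as in the previous proof, with $D(r)=w(0,-r^2)/r$. The limit is a positive caloric function on $\mathbb R\times(-\infty,0)$ with $W(0,t)\to0$, which is impossible. Hence $m=2$ and $k=n-1$.

By (4.5) and Proposition 5.1, $a\sim-b$ and $v(b\xi,t)/h\to\xi^{n-1}$ locally uniformly in $(-1,1)$. By (6.1), $|v|\le(1+o(1))h$ near both tips. Since $u_\pm=\pm v/2$ and the graphs meet at the tips, the Hausdorff convergence follows. ∎

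**Remark 8.1.** For completeness, we check that vanishing $n$-loops exist for every $n\ge2$ (compare [A+]). Let $\Delta$ be the simplex $-1=x_0\le x_1\le\dots\le x_n=1$, and start the flow from
$$u=\sqrt{1-x^2}\,\prod_{l=1}^{n-1}(x-x_l).$$
Let $T_*$ be the supremum of the times up to which the flow is smooth and has $n-1$ crossings, with $T_*=0$ on $\partial\Delta$. Let $S_l$ be the limit at $T_*$ of the area of the $l$-th lobe. Each lobe loses area at rate at most $2\pi$, and the end lobes lose it at rate at least $\pi$.

If the flow is singular at $T_*$, interior estimates put the singular point at an end of the limiting $x$-interval. It absorbs a crossing by Corollary 1.4, so an end lobe has $S_l=0$. Otherwise two zeros merge, and again some $S_l=0$.

The time $T_*$ is lower semicontinuous, because transversal crossings are stable. It is also upper semicontinuous. If an end lobe vanishes, this follows from the lower bound on its rate of area loss. Otherwise the flow continues smoothly and soon has fewer crossings, all transversal.

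So the closed sets $\{S_l=0\}$ cover $\Delta$, and the $l$-th contains the face $\{x_{l-1}=x_l\}$. By Sperner's covering theorem they have a common point, which must be interior. There all lobes vanish together. Then $b-a\to0$, since $u(\cdot,T_*)$ cannot vanish on an interval. The limit cannot be a vertical segment either, since its ends would be singular points absorbing no crossing. So the curve shrinks to a point.

We close with the Harnack inequality used above.

**Theorem 8.2.** *For $R\ge2$ and $k\ge0$ there is $C=C(R,k)$ with the following property. Let $w$ be a smooth solution of $w_t=Aw_{xx}+Bw_x$ on $[-2R,2R]\times[-2R,0]$, where*
$$\tfrac12\le A\le1,\qquad|A_x|+|A_t|+|B|\le1.$$
*If $w(\cdot,t)$ has at most $k$ sign changes for every $t$, then*
$$\sup_{[-R,R]\times[-R,-1/R]}|w|\le C\sup_{|x|\le1}|w(x,0)|.$$

*Proof.* Fix a smooth $\omega:[-2R,0]\to[1,2R]$ with $\omega(0)=1$ and $\omega=2R$ for $t\le-1/R$. On $\Omega=\{|x|\le\omega(t)\}$ put
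$$d=\omega^2-x^2,\qquad\Phi_i=d^{\,i}\,(t+2R)^i\,e^{i^2t}.$$
It suffices to find an integer $i$ such that every $w$ as in the statement satisfies
$$\max_\Omega|w|\Phi_i\le i\max_{\Omega\cap\{t=0\}}|w|\Phi_i.\tag{8.1}$$

Suppose that for each $i$ some $w_i$ violates (8.1). Let $(x_i,t_i)$ maximize $|w_i|\Phi_i$, let $d_i=d(x_i,t_i)$, and define $r_i$ by
$$r_i^{-2}=\Big(\frac{2ix_i}{d_i}\Big)^2+\frac i{t_i+2R}+i^2.$$
Since $d\ge\frac34$ where $|x|\le\frac12$, we have
$$ir_i\le1,\qquad ir_i\le Cd_i,\qquad ir_i^2\le t_i+2R.$$
By Taylor expansion, along a subsequence,
$$\frac{\Phi_i(x_i+r_ix,\ t_i+r_i^2t)}{\Phi_i(x_i,t_i)}\to e^{-\lambda x+\mu t}$$
locally uniformly, where $\mu\ge0$ and $\lambda^2+\mu=1$.

By interior estimates, $w_i(x_i+r_ix,\,t_i+r_i^2t)/w_i(x_i,t_i)$ subconverges to a solution of $W_t=A_0W_{xx}$, with $A_0$ constant, such that
$$W(0,0)=1,\qquad|W|\le e^{\lambda x-\mu t}.$$
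It is defined for all $x$ and for $t\le t_*=\lim|t_i|/r_i^2\in[0,\infty]$. If $t_*<\infty$, the failure of (8.1) gives $W(\cdot,t_*)=0$, and we extend $W$ by zero.

In either case $V=We^{-\lambda x+\mu t}$ is a bounded nonzero solution on $\mathbb R^2$ of
$$V_t=A_0(V_{xx}+2\lambda V_x+\lambda^2V)+\mu V.$$
The symbol of this equation vanishes at exactly two real points. Their spatial frequencies are $\pm\xi_0$, where $\xi_0^2=\lambda^2+\mu/A_0>0$. The Fourier transform of $V$ is supported at these two points, and $V$ is bounded. Hence
$$V=C\cos\big(\xi_0(x+2A_0\lambda t)+\phi\big),\qquad C\neq0.$$
So $W(\cdot,0)$ changes sign infinitely often. Then $w_i(\cdot,t_i)$ has more than $k$ sign changes for large $i$, a contradiction. ∎
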